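# Birational classification of Fano 3-folds with an anticanonical pencil

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a 3-fold with $h^0(-K)\ge 2$ is birational to a conic bundle, to a del Pezzo fibration, or to a Mori–Fano 3-fold with one of 44 explicit Hilbert series. In 43 cases this model is a weighted complete intersection of codimension at most 2. The last case occurs in codimension 4, and none of the 44 can be omitted. In particular, the list contains every birationally rigid Fano 3-fold with $h^0(-K)\ge2$.

## 1. Introduction

The Minimal Model Program (MMP) turns a uniruled 3-fold into a conic bundle, a del Pezzo fibration, or a *Mori–Fano 3-fold*, that is, a $\mathbb Q$-factorial terminal Fano 3-fold of Picard rank 1. There are tens of thousands of candidate Hilbert series for the last class, and no biregular classification is known. Abban and Okada [AO] proposed to classify instead the *solid* ones, which are birational to no conic bundle and to no del Pezzo fibration. They asked whether these exist in high codimension.

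The problem has been studied family by family, following the codimension of the anticanonical embedding. The quasi-smooth members of the 95 families of index 1 hypersurfaces are birationally rigid [CPR, CP], and Okada [O3] determined the solid hypersurfaces of higher index. Rigidity holds for general members of 19 families in codimension 2 [IPu, O1, AZ] and of three families in codimension 3 [AO]. In codimension 4, Okada [O2] found superrigid examples. Campo [Ca] constructed the links from Tom centres, and showed that the codimension drops whenever such a link ends at a Fano 3-fold. See [DO] for a survey.

Our Main Theorem 2.1 shows that this descent is a general phenomenon and says where it stops. The only hypothesis is $h^0(-K)\ge2$. Nothing is assumed about codimension, Fano index, singularities, equations or generality.

Instead of running individual links, we choose the Mori–Fano model with the largest Hilbert function and study it through its anticanonical K3 surfaces. Changing the model to improve the anticanonical system is an idea of Alexeev [Al]. The substitution in Section 4.3 is the one behind the links of [CM, BZ, O1].

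Section 3 sets up the tools and Section 4 proves the Main Theorem. In Section 5 we construct a solid Fano 3-fold in codimension 4 whose codimension cannot be lowered.

## 2. The Main Theorem

We work over $\mathbb C$. For a Fano 3-fold $X$ we write
$$R=R(X)=\bigoplus_m H^0(X,-mK_X),\qquad h(m)=\dim R_m,\qquad g=h(1)-2.$$
The function $h$ is determined by $g$ and the basket of singularities. In a basket, $\beta/r$ stands for the point $\frac1r(1,\alpha,r-\alpha)$, where $\alpha,\beta\le r/2$ and $\alpha\beta\equiv\pm1 \bmod r$. We abbreviate $1/r$ to $r$, and exponents denote repetition.

Table 1 lists the 41 families $X_d\subset\mathbb P(1,1,a,b,c)$ among the 95 of [IF]. Here $d=1+a+b+c$.

| $g$ | basket: $(a,b,c)$ |
|---|---|
| 3 | ∅: (1,1,1) |
| 2 | ∅: (1,1,3); {2}: (1,1,2) |
| 1 | {2}: (1,4,6); {3}: (1,3,5); {4}: (1,3,4); {2,2}: (1,2,4); {2,3}: (1,2,3); {2,2,2}: (1,2,2) |
| 0 | {2,3,7}: (6,14,21); {2,3,8}: (6,8,15); {2,3,9}: (6,8,9); {2,4,5}: (4,10,15); {2,4,6}: (4,6,11); {2,4,7}: (4,6,7); {2,5,5}: (4,5,10); {2,5,6}: (4,5,6); {3,3,4}: (3,8,12); {3,3,5}: (3,5,9); {3,3,6}: (3,5,6); {3,4,4}: (3,4,8); {3,4,5}: (3,4,5); {4,4,4}: (3,4,4) |
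| 0 | {2,2,2,3}: (2,6,9); {2,2,2,4}: (2,4,7); {2,2,2,5}: (2,4,5); {2,2,3,3}: (2,3,6); {2,2,3,4}: (2,3,4); {2,3,3,3}: (2,3,3); {2⁵}: (2,2,5); {2⁴,3}: (2,2,3) |
| 0 | {2/5,2,2}: (2,5,8); {2/5,2,3}: (2,3,5); {3/7,2}: (2,5,7); {2/7,3}: (3,7,11); {2/7,4}: (3,4,7); {2/5,6}: (5,12,18); {2/5,7}: (5,7,13); {2/5,8}: (5,7,8); {2/9,2}: (4,9,14); {3/10}: (3,7,10) |

*Table 1.*

**Theorem 2.1.** *Let $X$ be a normal projective 3-fold with $h^0(-K_X)\ge2$. Then $X$ is birational to a conic bundle, to a del Pezzo fibration, or to a Mori–Fano 3-fold of one of the following kinds:*

**(i)** *$X_d\subset\mathbb P(1,1,a,b,c)$ or $X_{d/2,\,d}\subset\mathbb P(1,1,a,b,c,d/2)$, with $(a,b,c)$ in Table 1;*

**(ii)** *$X_{2,3}\subset\mathbb P^5$ or $X_{4,6}\subset\mathbb P(1,1,2,2,2,3)$;*

**(iii)** *a 3-fold with $g=0$ and basket $7\times\frac12(1,1,1)$.*

*If $X$ is a birationally rigid Mori–Fano 3-fold, then $X$ itself is of one of these kinds.*

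The second form in (i) is a degeneration of the first, as a double quadric is a degeneration of a quartic.

**Theorem 2.2.** *There is a solid Mori–Fano 3-fold $X$ of kind (iii) such that every Mori fibre space birational to $X$ is again of kind (iii), and has codimension 4 in $\mathbb P(1^2,2^4,3^2)$.*

General members of the 43 families in (i) and (ii) are birationally rigid, so none of the 44 Hilbert series can be omitted. The hypothesis cannot be weakened to $h^0(-K_X)\ge1$, because of the rigid examples in [AO, O2]. We do not treat $h^0(-K_X)\le1$, and we do not decide which special members of the list are solid.

## 3. The input data

### 3.1. Thresholds and optimal models

Let $V$ be a finite-dimensional space of rational sections of a divisor on a uniruled 3-fold, with $\dim V\ge2$. Take a smooth projective model $W$ on which $V$ defines a free linear system $M$, and put
$$\tau(V)=\sup\{t\in\mathbb Q_{\ge0} : M+tK_W \text{ is } \mathbb Q\text{-effective}\}.$$
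This is a form of the virtual threshold of canonical adjunction [Pu], and it is independent of $W$. Write $M_{X'}$ for the mobile system defined by $V$ on a normal projective model $X'$. If $t<\tau(V)$, then $M_{X'}+tK_{X'}$ is $\mathbb Q$-effective.

On a Mori–Fano 3-fold we define $\deg D$ by $D\equiv-(\deg D)K$. We use the fact that a pseudoeffective log canonical divisor on a 3-fold is $\mathbb Q$-effective [KMM].

**Lemma 3.1.** *Let $X$ be uniruled and solid.*

1. *$\tau(V)$ is the minimum of $\deg M_{X'}$ over the Mori–Fano models $X'$ of $X$, and $\tau(V)\ge1$.*
2. *If $-K_{X'}-M_{X'}$ is $\mathbb Q$-effective on a normal projective model $X'$, then $\tau(V)=1$, $M_{X'}\sim_{\mathbb Q}-K_{X'}$, and $(X',M_{X'})$ is canonical.*

*Proof.* (1) Clearly $\tau(V)\le\deg M_{X'}$. For rational $t>\tau(V)$, take a general boundary $\Delta\sim_{\mathbb Q}M/t$ with $(W,\Delta)$ terminal, and run a $(K_W+\Delta)$-MMP. The components of $\Delta$ move, so they are not contracted and the pair stays terminal. By solidity the MMP ends at a Mori–Fano 3-fold $X'$, and $\deg M_{X'}<t$. These degrees form a discrete set by boundedness [K1], so the minimum is attained and equals $\tau(V)$.

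If $\deg M_{X'}<1$, the components of a general member are uniruled by adjunction. A relative MMP over the base of a pencil in $M_{X'}$ then contradicts solidity.

(2) By (1), $K_W+M$ is pseudoeffective, so $K_W+M\sim_{\mathbb Q}N\ge0$. The push-forward of $N$ to $X'$ and its negative are both $\mathbb Q$-effective, so $N$ is exceptional. The three assertions follow. ∎

In particular, a pencil $\Lambda\subset H^0(-K_X)$ on a solid 3-fold satisfies $K_W+M\sim N$, with $N$ integral, effective and exceptional. We call a prime divisor over $X$ *crepant* if its coefficient in $N$ is zero. Prime divisors on $X$ are crepant. So is the exceptional divisor of a Kawamata blow-up, since its discrepancy is less than 1.

**Definition 3.2.** An *improvement* of a Mori–Fano 3-fold $X$ consists of a pencil $\Lambda\subset R_1$ and spaces $V_m$ of rational sections of $-mK_X$, for $1\le m\le n$, such that
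$$\Lambda\subset V_1,\quad \Lambda V_m\subset V_{m+1},\quad \tau(V_n)\le n,\quad \dim V_m\ge h(m),\quad \dim V_n>h(n).$$
We call $X$ *optimal* if it is solid, $g\ge0$, and it has no improvement.

**Lemma 3.3.** *Let $X$ be a solid normal projective 3-fold with $h^0(-K_X)\ge2$. A Mori–Fano model of $X$ with lexicographically maximal Hilbert function is optimal.*

*Proof.* Such a model exists by boundedness. By Lemma 3.1, an anticanonical pencil has degree 1 on some Mori–Fano model. There $K+M$ is effective and numerically trivial, so $M\sim-K$. Hence the maximal model has $g\ge0$.

Suppose that it has an improvement with $\Lambda=\langle x_0,x_1\rangle$. Put $x=x_1/x_0$ and divide each $V_m$ by $x_0^m$. Choose a Mori–Fano model $X'$ on which $V_n$ has degree at most $n$, and let $S'$ be the polar divisor of $x$ on $X'$.

Since $1,x^n\in V_n$ and $\deg S'\ge1$, we have $\deg S'=1$ and $V_n\subset H^0(nS')$. As above, $S'\sim-K_{X'}$. For $f\in V_m$, both $f$ and $x^{n-m}f$ lie in $H^0(nS')$, so $f\in H^0(mS')$. Thus $X'$ has a larger Hilbert function, a contradiction. ∎

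**Lemma 3.4.** *Let $X$ be solid, and let $R'$ be a graded domain of rational sections of the $-mK_X$ containing a pencil $\Lambda\subset H^0(-K_X)$. Suppose that $\operatorname{Proj}R'$ is birational to $X$ by these sections, and that $R'$ is a weighted complete intersection with $\iota=\sum(\text{weights})-\sum(\text{degrees})\ge1$. Then $\iota=1$ and $\tau(R'_n)\le n$ for all $n\ge1$.*

*Proof.* On the normalisation of $\operatorname{Proj}R'$, adjunction gives $K+\Delta\sim_{\mathbb Q}\mathcal O(-\iota)$ with $\Delta\ge0$. So $\tau(R'_n)\le n/\iota$, while $\tau(R'_1)\ge1$. ∎

**Lemma 3.5.** *A very general fibre of a one-parameter deformation of an optimal $X$ is optimal.*

*Proof.* The nearby fibres are Mori–Fano 3-folds with the same Hilbert function [dFH]. A very general fibre is abstractly isomorphic to the geometric generic fibre. So if the lemma fails, then after a base change the generic fibre has either an improvement or a pencil with $\tau=0$.

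Reduction along $X$ sends a space $V$ of rational sections to a space $\bar V$ of the same dimension. It respects products and regular sections. It therefore suffices to prove $\tau(\bar V)\le\tau(V)$.

Take a resolution $\mathcal W$ of the total space on which $V$ extends to a relatively free system $\mathcal M$, and on which the transform $W_0$ of $X$ is smooth. Then $\mathcal M|_{W_0}$ is the system of $\bar V$. For $t>\tau(V)$ choose a general $\Delta\sim_{\mathbb Q}\mathcal M/t$, and run a $(K_{\mathcal W}+W_0+\Delta)$-MMP over the base. It ends with a Mori fibre space [BCHM].

At some step, divisorial or final, the transform $W_0'$ of $W_0$ is covered by contracted curves. Then $(K+W_0'+\Delta')|_{W_0'}$ is not pseudoeffective. By adjunction it exceeds $K_{W_0'}+\bar M_{W'_0}/t$ by an effective divisor. Hence $t\ge\tau(\bar V)$. ∎

### 3.2. The K3 section

**Proposition 3.6.** *Every optimal 3-fold deforms to an optimal $X$ with the following properties, where $S\in|-K_X|$ is very general.*

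1. *$X$ has only quotient points $\frac1r(1,\alpha,r-\alpha)$. At each of them $S$ is cut out by the first coordinate, and $S$ is smooth elsewhere.*
2. *$S$ has Picard rank 1, and restriction $\operatorname{Cl}X\to\operatorname{Cl}S$ is an isomorphism.*
3. *$H^0(X,L)\to H^0(S,L)$ is onto for every Weil divisor $L$.*

*Proof.* By Lemma 3.1(2), the general anticanonical divisor has Du Val singularities. Sano proved that a terminal Fano 3-fold with such a divisor deforms to a pair satisfying (1), and that deformations of the pair are unobstructed [Sa, Theorem 1.9 and Section 4]. Take a very general deformation of this pair. It is optimal by Lemma 3.5.

We follow [Be], regarding $X$ and $S$ as orbifolds. Since $T_X(-S)=\Omega^2_X$, the cokernel of $H^1(T_X(-\log S))\to H^1(T_S)$ embeds in $H^2(\Omega_X^2)=\mathbb C$. So only multiples of $K_X|_S$ stay of type $(1,1)$, and $\rho(S)=1$.

The complement $X\setminus S$ is smooth and affine, so its $H^2_c$ vanishes and its $H^3_c$ is torsion free. Therefore restriction on the integral $H^2$ of the orbifolds is injective with torsion-free cokernel. This gives (2). Finally, $H^1(X,K_X+L)=0$ by Kawamata–Viehweg vanishing and duality, which gives (3). ∎

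*Until the end of Section 4.3, $X$ is as in this proposition.* Put $A=-K_X|_S$ and $h_S(m)=h^0(mA)=h(m)-h(m-1)$. Let $\Lambda=\langle x_0,x_1\rangle$ be a general pencil with $S=\{x_0=0\}$. Let $C$ be its base curve and put $x=x_1/x_0$.

A point $P$ of index $r$ gives a chain $e_{P,1},\dots,e_{P,r-1}$ on the minimal resolution $\tilde S$, which is a K3 surface. We write $E\subset Y$ for the Kawamata blow-up of $P$, so that $E=\mathbb P(1,\alpha,r-\alpha)$ and $-K_Y|_E=\mathcal O(1)$. We have $R(Y)_m=R_m$ for $m<r$, and $R(Y)_r$ has codimension at most 1 in $R_r$. By Lemma 3.1(2),
$$h^0(Y,-K_Y-E)\le1.\tag{3.1}$$

Suppose that $g\ge1$. Then $C$ is integral, since otherwise a class of degree less than 1 would move on $S$, hence on $X$. Its strict transform on $\tilde S$ moves, so it is smooth of genus $g$ [SD].

Suppose that $g=0$. Then every component $\Gamma$ of $C$ has $h^0(S,\Gamma)=1$, and its strict transform is a $(-2)$-curve.

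In both cases a component meets each chain at most once, and transversally. Otherwise, adding part of the chain would raise its self-intersection and give too many sections. If $C$ is integral, its class is $A$, so it meets the chain of a point $\beta/r$ at $e_{P,\beta}$, for a suitable numbering. If $g\ge1$, then (3.1) forces $\beta=1$ at every point.

### 3.3. Elliptic pencils

In this subsection $g=0$, and $a$ is the least $m$ with $h_S(m)>1$. Call a function on $X$ *elliptic* if it cuts an elliptic pencil on the general member of $\Lambda$. On a K3 surface, the moving part of a complete linear system with $h^0=2$ is an elliptic pencil [SD].

A rational section $u$ of $-nK_X$ defines a map to the Hirzebruch surface $\mathbb F_n$, with charts $(x,u/x_0^n)$ and $(1/x,u/x_1^n)$. Call a curve on a model of $\mathbb F_n$ *crepant* if a crepant divisor dominates it. A ruling is crepant as soon as the second coordinate is nonconstant on a component of the corresponding member of $\Lambda$.

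**Lemma 3.7.** *If $0\le n<a$ and $u/x_0^n$ is elliptic, then some ruling of $\mathbb F_n$ is not crepant.*

*Proof.* Resolve the map to $\pi\colon W\to\mathbb F_n$. Its general fibre has genus 1, so it is disjoint from $N$. Every curve other than a ruling is crepant, because the pencil is a morphism on $\tilde S$, where the 2-form has no zeros.

Suppose that all rulings are crepant too. Let $f$ be a ruling, and let $H$ be the class defined by $V_n=\operatorname{Sym}^n\Lambda+\mathbb Cu$. Then
$$M+tK_W\sim_{\mathbb Q}\pi^*(H-tf)+tN.$$
Sections of multiples of this divisor are functions on $\mathbb F_n$. As every curve is crepant, $N$ allows them no further poles. So this divisor is $\mathbb Q$-effective only if $H-tf$ is, and $\tau(V_n)\le n$.

For $n=0$ this contradicts Lemma 3.1. For $n>0$ it gives an improvement, with $V_m=\operatorname{Sym}^m\Lambda$ for $m<n$. ∎

Given a function $\varphi$, the *slope* of a valuation $v$ with $v(x)>0$ is $-v(\varphi)/v(x)$.

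**Lemma 3.8.** *Let $\varphi$ be elliptic, with a section defined over $\mathbb C(x)$. Suppose that the members of $\Lambda$ other than $\{x_1=0\}$ are integral, and that $\varphi$ is nonconstant on each of them. If $0\le n<a$ is an integer, there cannot be both a crepant divisor of slope $>n$ and a crepant divisor of slope $<n+1$.*

*Proof.* Suppose that both exist; they may coincide. Let $w_j$ be the monomial valuation of $\mathbb C(x,\varphi)$ with $w_j(x)=1$ and slope $j$. We show that $w_n$ is crepant. This contradicts Lemma 3.7 for $u=x_1^n\varphi$.

Take a sufficiently high smooth model $\Sigma\to\mathbb P^1_x$ of $\mathbb C(x,\varphi)$, with fibre $f$, containing the two given valuations. Kodaira's formula for $(W,-N)$ reads
$$K_\Sigma+B+J\sim_{\mathbb Q}-f,$$
with $J$ nef and $B$ the discriminant [Ko].

There are no multiple fibres, because there is a section. So on the minimal regular model over the generic point of a curve $\Theta\subset\Sigma$, the divisor $N$ is an integral multiple $n_\Theta\ge0$ of the fibre. The coefficient of $\Theta$ in $B$ then lies in $[-n_\Theta,1-n_\Theta)$. It is nonnegative exactly when $\Theta$ is crepant.

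Thus the negative part $B^-$ lies in fibres, and it contains no whole fibre. If $B^-\ne0$, some component $\Theta$ has $B^-\cdot\Theta<0$. Then $K_\Sigma\cdot\Theta<0$, so $\Theta$ is a $(-1)$-curve and we contract it. Repeating this, we reach a smooth surface $\Sigma'$ which contains the two given valuations and whose fibre components are all crepant.

Suppose that $w_n$ is not on $\Sigma'$. Since $w_n(x)=1$, it is extracted by successively blowing up smooth points of the fibre. It then meets just one other component $\Theta$, which has multiplicity 1. All the remaining components contract to points of $\Theta$ away from $w_n$.

Contracting $\Theta$ as well gives a point $x^n\varphi=\lambda$ of $w_n$. If $\lambda$ is finite, all components on $\Sigma'$ have slope $\le n$. If $\lambda=\infty$, then $\Theta=w_{n+1}$ and they all have slope $\ge n+1$. Either conclusion is a contradiction. ∎

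Let $\Gamma$ be a component of $C$. By Proposition 3.6, it is cut out by a prime divisor $D=\{\gamma=0\}$ of $X$. Suppose that $\Gamma$ meets the chains at positions $\beta_P\le r_P/2$, and put $\sigma=\sum\beta_P$. On $S$ we have $\Gamma^2=-2+\sum\beta_P(r_P-\beta_P)/r_P>0$, so $\sigma\ge3$. For $m\ge1$, Riemann–Roch and vanishing give
$$h^0(S,m\Gamma)=2-m^2+\sigma\binom m2-\sum_P\sum_{j\ge1}\max(0,\,m\beta_P-jr_P).\tag{3.2}$$
Let $k$ be the least $m$ with $h^0(m\Gamma)>1$. We exhibit an elliptic fibre $F$ on $\tilde S$ consisting of $k\Gamma$ and exceptional curves.

If $\sigma\ge4$, then $k=2$. Choose integers $0\le\eta_P\le\beta_P$ with sum 4, and put
$$F=2\Gamma+\sum_{P,j}\max(0,\eta_P-|j-\beta_P|)\,e_{P,j}.\tag{3.3}$$
This divisor is connected, has a reduced component, and is orthogonal to all its components. So it is a fibre. If $\eta_P\ge1$ and $2\beta_P<r_P$, then $e_{P,\beta_P+\eta_P}$ is a section.

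If $\sigma=3$, then $\Gamma$ and its chains form a tree with three arms. We list the cases, writing the data $\beta_P/r_P$ as for baskets. The value of $k$ comes from (3.2).

| data of $\Gamma$ | $k$ | $F$ |
|---|---|---|
| $\{r_1,r_2,r_3\}$, all $r_i\ge3$ | 3 | $\tilde E_6$ |
| $\{2,r_2,r_3\}$, $r_2,r_3\ge4$ | 4 | $\tilde E_7$ |
| $\{2,3,r\}$, $r\ge7$ | 6 | $\tilde E_8$ |
| $\{2/r,s\}$, $r\ge6$, $s\ge3$ | 3 | $\tilde E_7$ |
| $\{2/r,2\}$, $r\ge9$ | 4 | $\tilde E_8$ |
| $\{2/5,s\}$, $s\ge6$ | 5 | $\tilde E_8$ |
| $\{3/r\}$, $r\ge10$ | 3 | $\tilde E_8$ |

*Table 2.*

Since $\Gamma^2>0$, the tree strictly contains the diagram of $F$. The next vertex on a longer arm is a section.

**Lemma 3.9.** *Let $z\in H^0(X,kD)$ be such that $\varphi=z/\gamma^k$ cuts out $|F|$ on $S$. Then $\varphi$ is elliptic, and it is nonconstant on every integral member of $\Lambda$ other than $D$. The sections found above are defined over $\mathbb C(x)$.*

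*Proof.* The restriction $z|_\Gamma$ is nonzero. It vanishes only at singular points, to orders determined by the coefficients of $F$. So the same construction on another very general member of $\Lambda$ gives the same restriction to $\Gamma$, up to a scalar. As $h^0((k-1)\Gamma)=1$, this restriction determines the section modulo $\gamma^k$. Hence $\varphi$ is elliptic.

No $z-\lambda\gamma^k$ vanishes on $\Gamma$, and $\Gamma$ lies on all members of $\Lambda$. This gives the second claim. Finally, the curves $e_{P,j}$ are cut out by the divisors of the economic resolution of $P\in X$, so they are defined over $\mathbb C(x)$. ∎

## 4. Description of the optimal models and proof of the Main Theorem

We first determine the basket of the 3-fold $X$ of Proposition 3.6. We then return to an arbitrary optimal model and find its equations.

### 4.1. The base curve is integral

Suppose that $C=\sum m_iC_i$ is not integral, so that $g=0$. The $C_i$ lift to prime divisors $D_i$, and we take $\{x_1=0\}=\sum m_iD_i$. A class of degree less than 1 contains at most one effective divisor, so the other members of $\Lambda$ are integral.

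*Suppose that $C=q\Gamma$ with $q\ge2$.* Then $q<k$, so $\sigma=3$. Since $A$ generates the local class groups, $q$ is coprime to all the indices. Table 2 now shows that $q$ does not divide $k$. The divisor $D$ has slope $k/q$, and $n=\lfloor k/q\rfloor<a$ because $nq<k$. This contradicts Lemma 3.8.

*Suppose that $C$ has two distinct components.* Let $\Gamma=C_1$ be one of least degree, so that $\deg D_1\le\frac12$. The slope of $D_1$ is positive and that of $D_2$ is not. If $F$ can be chosen with a section, this contradicts Lemma 3.8 for $n=0$.

Otherwise $k=2$, and all singular points on $\Gamma$ have even index. The pencil $\langle z,\gamma^2\rangle$ has degree at most 1. It passes through one of these points $P$, because $z|_\Gamma$ has a zero. Its local class at $P$ is an even multiple of $K_X$, so its order along $E$ is at least $2/r$. The discrepancy of $E$ is $1/r$, which contradicts Lemma 3.1(2).

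Hence $C$ is integral, and so is every member of $\Lambda$.

### 4.2. Baskets containing a point with $\beta\ge2$

Let $P$ be such a point. Then $g=0$, and we apply Section 3.3 with $\Gamma=C$ and $k=a$. Since $\alpha\ge2$, we may choose $x_1\in H^0(-K_Y)$ vanishing on $E$. If $\sigma\ge4$ we choose $\eta_P\ge1$, so that $F$ has a section.

*Step 1: we have $\alpha\le a$ and $\sigma\le4$.* Suppose that $z|_E$ is a multiple of $x_0^a$. Subtracting this multiple, we may assume that $z$ vanishes on $E$. Then $\{x_1=0\}$ has slope $a$ and $E$ has slope $<a$. This contradicts Lemma 3.8 for $n=a-1$. If $\alpha>a$, then $x_0^a$ is the only monomial of degree $a$ on $E$. So $\alpha\le a$.

If $\sigma\ge5$, it follows that $a=\alpha=2$ and $\beta=(r-1)/2$. The order of $x_1$ along $e_{P,j}$ is
$$\min(j,\beta)\,\big(r-\max(j,\beta)\big)/r,\tag{4.1}$$
and $E$ cuts out the curve where this has fractional part $1/r$. Here that curve is $e_{P,2}$, and the order is $1+1/r$.

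Since $\sigma\ge5$, we can choose $1\le\eta_P\le\beta-1$ in (3.3). Then $z/x_1^2$ has at most a simple pole along $e_{P,2}$, so $z$ has order greater than $2/r$ there. Thus $z|_E$ is a multiple of $x_0^2$, which we have excluded. This proves Step 1.

We have $\alpha=(r-1)/2$ for a point $2/r$, and $\alpha=(r\pm1)/3$ for a point $3/r$. With Table 2, Step 1 leaves only the baskets
$$\{2/5,s,s'\},\ \{2/5,2/5\},\ \{3/7,s\},\ \{4/9\},\ \{2/7,s\},\ \{2/5,s\},\ \{2/9,2\},\ \{3/10\}.$$

*Step 2: the following baskets do not occur.* Take $P$ to be the first point, and write $h_E(m)=h^0(E,\mathcal O(m))$. The values of $h_S$ come from (3.2).

| basket | $A^2$ | $\frac{(r+1)^2}{r\alpha(r-\alpha)}$ | $m$ | $h_S(m)$ | $h_E(m)$ |
|---|---|---|---|---|---|
| $\{2/5,s,s'\}$, $s,s'\ge3$ | $<6/5$ | $6/5$ | 3 | 4 | 3 |
| $\{2/5,2,s\}$, $s\ge4$ | $<7/10$ | $6/5$ | 4 | 5 | 4 |
| $\{2/5,2/5\}$ | $2/5$ | $6/5$ | 5 | 7 | 5 |
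| $\{3/7,s\}$, $s\ge3$ | $<5/7$ | $32/35$ | 3 | 3 | 2 |
| $\{4/9\}$ | $2/9$ | $50/63$ | 5 | 4 | 3 |
| $\{2/7,s\}$, $s\ge5$ | $<3/7$ | $16/21$ | 5 | 4 | 3 |

Write $\{x_1=0\}=G+E$ on $Y$, and let $S_Y$ be the strict transform of $S$. In each row, (4.1) gives the order $1+1/r$ along $e=E\cap S_Y$. So $G|_{S_Y}$ is the strict transform of $C$. Its square is the second column minus the third, which is negative. Hence $G|_{S_Y}$ and $e$ span the effective cone of $S_Y$.

Put $V_j=H^0(Y,-jK_Y+G)$. If $M+tK_Y$ is $\mathbb Q$-effective for this system, then so is $(j+1-t)G+(j-t)E$. Restriction to a very general $S_Y$ gives $t\le j$. Thus $\tau(V_j)\le j$.

We have $V_j\supset R_j$ for $j<r$, and $V_{m-1}\cong H^0(-mK_Y-E)$. Therefore
$$\dim V_{m-1}-h(m-1)\ \ge\ h_S(m)-h_E(m)-\epsilon,$$
where $\epsilon=0$ if $m<r$ and $\epsilon=1$ if $m=r$. This is positive in every row, so $X$ has an improvement.

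*Step 3: $\{2/5,s\}$ with $s\ge9$ does not occur.* By (3.2), the generators of $R$ in degrees up to 7 are $x_0,x_1$ and forms $y_5,y_7$ of degrees 5 and 7. Blow up the point of index $s$, so that $E=\mathbb P(1,1,s-1)$. Subtracting forms in $x_0,x_1$, we may assume that $y_5$ and $y_7$ vanish on $E$.

On $S_Y$, the sections of degree 7 vanishing on $E\cap S_Y$ are spanned by $y_7$ and $x_1^2y_5$. So $u=y_7/y_5$ gives an elliptic function $u/x_0^2$. As $y_5$ and $y_7$ are minimal generators, every member of $\Lambda$ dominates its ruling. This contradicts Lemma 3.7, since $2<a=5$.

The surviving baskets are exactly the ten in the last row of Table 1.

### 4.3. Baskets with all $\beta=1$

Suppose first that $X$ is smooth. We use the classification [IPr]. In index at least 2, a class of degree less than 1 moves. In index 1, the 3-folds of genus $5,7,8,9,10,12$ are birational to conic bundles. Genus 6 is excluded in the Appendix. This leaves index 1 and $g\le4$.

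Now let $X$ be singular. Since $h_E(1)\le3$, (3.1) gives $g\le2$. At each singular point $x_0,x_1$ are orbifold coordinates. So $C$ is a smooth orbifold curve of genus $g$, with $K_C=-K_X|_C$.

After the Kawamata blow-up of a point of index $r$, the base curve of $\Lambda$ is the same curve with $r$ replaced by $r-1$. Repeating this, we can *lower* the indices at will, a point of index 1 being dropped. If the new orbifold curve has $\deg K_C>0$, the resulting 3-fold $Y$ is a weak Fano. By vanishing, $R(Y)/(x_0,x_1)$ is then the canonical ring of that curve.

For the baskets of Table 1 with all $\beta=1$ and $g\le2$, this canonical ring is a hypersurface of degree $d$ with weights $a,b,c$. This is a theorem of Dolgachev, Sherbak and Wagreich; see [Wa] or [Eb, Section 4]. In these cases $R(Y)$ is a hypersurface too.

Suppose that $X$ is not in Table 1, and does not have $g=0$ and basket $\{2^6\}$ or $\{2^7\}$. By inspection, its basket can be lowered to one of the following. In the starred cases no point is dropped.

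- $g=2$: {3}, {2,2}.
- $g=1$: {5}\*, {2,4}, {3,3}\*, {2,2,3}, {2⁴}.
- $g=0$, three points: {2,3,10}\*, {2,4,8}\*, {2,5,7}, {2,6,6}\*, {3,3,7}\*, {3,4,6}, {3,5,5}\*, {4,4,5}.
- $g=0$, four or five points: {2,2,2,6}\*, {2,2,3,5}, {2,2,4,4}\*, {2,3,3,4}, {3⁴}, {2⁴,4}, {2³,3,3}.
- $g=0$, at least six points: {2⁵,3}, {2⁸}.

Blow up a point of largest index $r$ once more, obtaining $E=\mathbb P(1,1,r-1)\subset Y$.

*The first four lines.* The basket of $Y$ is in Table 1. Its weights are $r-1$ and two others, $d_1\le d_2$. The difference $\delta=d_2-d_1$ is 2 in the starred cases and at most 1 otherwise. Hence $R(Y)_m=R_m$ for $m\le\delta$.

In every case $\lfloor(r-1)K_C\rfloor$ is base point free on the underlying curve. So we can choose the generator $z$ of degree $r-1$ such that $x_0,x_1,z$ restrict to coordinates on $E$. We can then choose the other generators $y_1,y_2$, of degrees $d_1,d_2$, to vanish on $E$. The equation of $R(Y)$ lies in the ideal $(y_1,y_2)$.

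Substitute $y_2=uy_1$ and divide by $y_1$. This gives a relation of degree at most $d-d_1$ among $x_0,x_1,z,y_1,u$, whose weights add up to $d+1-d_1$. If $\delta=0$, the fibres of the function $u$ are uniruled by adjunction, contradicting solidity. If $\delta>0$, Lemma 3.4 applies to $R(Y)[u]$. This ring has the new element $u$ in degree $\delta$, so it gives an improvement.

*The basket $\{2^5,3\}$.* Here $Y$ has basket $\{2^6\}$, and $\dim R(Y)_2=6$. The restriction to the 4-dimensional space $H^0(E,\mathcal O(2))$ is onto. Its kernel $\langle y_1,y_2\rangle$ cuts a complete pencil on $S_Y$, and $y_2/y_1$ is nonconstant on $C$. This contradicts Lemma 3.7 for $n=0$.

*The basket $\{2^8\}$.* Here $\dim R(Y)_2=7$ and $E=\mathbb P^2$, with coordinates $x_0,x_1,z$. The space
$$U=\{y\in R(Y)_2: y|_E\in z\Lambda\}$$
has dimension 3 and restricts injectively to $C$. Define $\ell\colon U\to\Lambda$ by $y|_E=z\,\ell(y)$. On the member $\{x'=0\}$ of $\Lambda$, the sections of degree 2 vanishing along $E$ are exactly $\ell^{-1}(\mathbb Cx')$. There are three cases.

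- If $\ell=0$, take the pencil of those $y\in U$ that vanish at a fixed singular point of $Y$.
- If $\ell$ has rank 1, take the pencil $\ker\ell$.
- If $\ell$ has rank 2, choose a basis with $\ell(y_0)=x_0$, $\ell(y_1)=x_1$, $\ell(y_2)=0$, and take $u=(x_1y_0-x_0y_1)/y_2$.

Each choice gives a complete pencil on the resolution of the general member. On every member it gives a nonconstant function, as one sees by restricting to $C$. This contradicts Lemma 3.7, with $n=0$ in the first two cases and $n=1$ in the third.

The basket $\{2^6\}$ with $g=0$ is that of $X_{4,6}$. We have therefore proved the first part of the next statement.

**Proposition 4.1.** *Every optimal 3-fold $X$ has one of the 44 Hilbert series of Theorem 2.1. All members of $|-K_X|$ are integral.*

*Proof of the second part.* Consider the deformation given by Proposition 3.6. If $g=0$, the claim holds there by Section 4.1. If $g\ge1$, it is a smooth Fano 3-fold of index 1 or a quasi-smooth hypersurface, so $K$ generates its class group. Weil divisor classes extend to deformations of $X$ [To, Section 4], and their sections extend because $H^1=0$. So a non-integral member of $|-K_X|$ would persist. ∎

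### 4.4. The equations

Let $X$ be any optimal 3-fold. By Proposition 4.1, every nonzero linear form is prime in $R$. Choose independent $x_0,x_1\in R_1$, and let $x_2$ be a form of least degree outside $\mathbb C[x_0,x_1]$.

**Lemma 4.2.** *The forms $x_0,x_1,x_2$ are algebraically independent. Every form of $R$ that is algebraic over $\mathbb C[x_0,x_1,x_2]$ lies in this ring.*

*Proof.* The members of the pencil are integral. So $\mathbb C(x)$ is algebraically closed in $\mathbb C(X)$, and a form algebraic over $\mathbb C[x_0,x_1]$ is a polynomial in $x_0,x_1$. This gives the first claim.

Let $L$ be the algebraic closure of $\mathbb C(x,x_2/x_0^{\deg x_2})$ in $\mathbb C(X)$. It is the function field of a curve over $\mathbb C(x)$ dominated by a K3 surface, so this curve is rational. Each member of the pencil induces a valuation of $L$ of multiplicity 1 over $\mathbb P^1$. These valuations are the rulings of a model $\mathbb F_n$ of $L$.

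The functions in $L\cap R_m/x_0^m$ may have a pole of order $m$ along the ruling at infinity. They may also have arbitrary poles along the curves not dominated by a divisor of $X$, and they have no other poles. Since $R_0=\mathbb C$, such a curve cannot move, so it is the negative section. Hence these forms make up a polynomial ring with weights $1,1,n$, and this ring must be $\mathbb C[x_0,x_1,x_2]$. ∎

For a graded subring $R'\subset R$ of dimension 4 containing $x_0$, let $\mu(R')$ be the degree of $\mathcal O(1)$ on $\operatorname{Proj}R'$. Let $k$ now denote the degree of $X\dashrightarrow\operatorname{Proj}R'$. Then
$$k\,\mu(R')\le(-K_X)^3.\tag{4.2}$$
If equality holds, then $R'$ has no base points, so $R$ is integral over $R'$.

**The Hilbert series of Table 1.** Choose further generators $x_3,x_4$ of degrees $b,c$. By Lemma 4.2, $x_0,\dots,x_4$ generate a ring $R'=\mathbb C[x_0,\dots,x_4]/(Q)$, where $Q$ is irreducible and involves $x_4$. Its degree $e$ satisfies $c<e\le d$. If $e=d$, then $R=R'$.

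Suppose that $e<d$. Lemma 3.4 gives $k\ge2$, and (4.2) gives $ke\le d\le3c+1$. So $k=2$ and $e\le d/2$.

We claim that $R'$ is factorial. For a linear form $\ell$, the domain $R/\ell$ agrees with a polynomial ring in degrees less than $e$. So $Q$ is irreducible modulo $\ell$, and $\ell$ is prime in $R'$. If $c=1$, it follows that $Q$ is a quadric of rank 5. If $c\ge2$, then $e<2c$, so $Q$ is linear in $x_4$. The coefficient of $x_4$ has degree $e-c\le(a+1)/2$, so it is a product of linear forms. In both cases Nagata's criterion proves the claim.

By the Hilbert series, there is a form $w\in R_e\setminus R'_e$. We claim that $w\notin\operatorname{Frac}R'$. Suppose that $w=p/f$ with $p,f$ coprime in $R'$. Then $R'[w]=R'[T]/(fT-p)$, and (4.2) gives $e+\deg f\le d/2$. In particular $c+2\le d/2$, so $(a,b,c)$ is one of
$$(3,4,4),\quad(4,5,6),\quad(4,6,7),\quad(5,7,8),\quad(6,8,9).$$

Here $\deg f<a$, so $f$ has a linear factor $\ell$. Then $p$ is a nonzero element of the kernel of $R'/\ell\to R/\ell$. The least degree $e'$ of this kernel satisfies $e<e'\le d/2$. Modulo $\ell$, the other linear form divides neither $Q$ nor a kernel element of degree $e'$. So both $e$ and $e'$ lie in the semigroup generated by $a,b,c$. But in the five cases this semigroup has just one element in $(c,d/2]$, namely $6,8,8,10,12$ respectively. This proves the claim.

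Thus $R'[w]$ is birational to $X$. Since $R'[T]$ is factorial, $R'[w]$ is a complete intersection, and its second equation has degree at most $d$ by the Hilbert series. Lemma 3.4 shows that this degree is $d$. Hence $R=R'[w]$.

Finally, suppose that $2e<d$. Since $d<3e$, $e$ does not divide $d$, so $X$ contains the coordinate point of $w$. Its index is divisible by $e>c$, whereas all indices in the basket are at most $c$. So $e=d/2$, and $X$ is of kind (i).

**The Hilbert series of $X_{2,3}$.** Here $X$ is Gorenstein, and the image of $|-K_X|$ has dimension 3 by Lemma 4.2. So this system is free [SD]. If it had degree 2, its image would be a cubic scroll, which has reducible hyperplane sections. So it is birational. Its curve section is then a canonical curve of genus 4, and $X=X_{2,3}$.

**The Hilbert series of $X_{4,6}$.** As $x_0,x_1$ is a regular sequence, we find generators $x_0,x_1,y_1,y_2,y_3,w$ of degrees $1,1,2,2,2,3$ with no relation in degree at most 3. They satisfy a quartic relation $Q=\ell w+Q'(x,y)$. As above, $Q$ is irreducible modulo every linear form.

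If $\ell\ne0$, then $\mathbb C[x,y,w]/(Q)$ is factorial by Nagata's criterion. By Lemma 4.2 and the Hilbert series, our generators span a complete intersection of degrees 4 and $d'$, with $4\le d'\le6$. It has $\mu=d'/6>\frac12$, so it is birational to $X$ by (4.2). Lemma 3.4 gives $d'=6$, so it is all of $R$.

If $\ell=0$, put $R'=\mathbb C[x,y]/(Q)$. It is normal, since its fibres over $\mathbb P^1$ are integral quadrics. Lemma 3.4 and (4.2) give $k=2$, with equality in (4.2). So $w$ is integral over $R'$ and satisfies a monic quadratic equation. Again $X=X_{4,6}$.

*Proof of Theorem 2.1.* The 3-fold $X$ is uniruled. If it is solid, it has an optimal model by Lemma 3.3. That model is of kind (i), (ii) or (iii) by Proposition 4.1 and this subsection. A birationally rigid $X$ is its own optimal model. ∎

## 5. An example in codimension 4

We prove Theorem 2.2. Consider quasi-smooth Mori–Fano 3-folds $X$ of kind (iii) such that $\operatorname{Cl}X=\mathbb ZK_X$ and the base curve $C$ of $\Lambda=R_1$ is a smooth orbifold curve. The canonical ring of $C$ is generated by four forms of degree 2 and two of degree 3. So $X\subset\mathbb P(1^2,2^4,3^2)$ has codimension 4, and $|-2K_X|$ is free.

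Call such an $X$ *special* if, for the Kawamata blow-up $E\subset Y$ of a singular point $P$,

(∗) the system $|-2K_Y-E|$ consists of one divisor $G$, and $G$ meets $C$ at a point $q$ different from the seven marked points.

**Lemma 5.1.** *Condition (∗) and the point $q$ do not depend on $P$.*

*Proof.* The forms of degree 2 embed $C$ as a twisted cubic. For $t\in C$, take the quadric cone over this cubic with vertex $t$, and evaluate it on lifts of the coordinates to $R_2$. The result lies in $(x_0,x_1)$. Its class $L_t\in\Lambda\otimes H^0(3K_C)$ modulo $(x_0,x_1)^2$ is well defined up to a scalar.

Choose a coordinate $s$ on $C=\mathbb P^1$ vanishing at $P$, and let $y_i\in R_2$ lift $s^i$. Let $L^0,L^1,L^2$ be the classes of
$$y_0y_2-y_1^2,\qquad y_0y_3-y_1y_2,\qquad y_1y_3-y_2^2.$$
They are linear in $s$, and a syzygy of the twisted cubic gives $s^2L^0-sL^1+L^2=0$. Hence $L^0=\lambda$, $L^1=\lambda'+\lambda s$ and $L^2=\lambda's$ for some $\lambda,\lambda'\in\Lambda$. It follows that
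$$L_t=t^2L^0-tL^1+L^2=(t\lambda-\lambda')(t-s).$$

Take orbifold coordinates $x_0,x_1,z$ at $P$, with $s=z^2$ on $C$. The first two relations show that $y_2|_E=\lambda z$ and $y_3|_E=\lambda'z$ modulo $\operatorname{Sym}^2\Lambda$, while $y_1|_E$ involves $z^2$. So the sections of $-2K_Y-E$ correspond to the pairs $(c_2,c_3)$ with $c_2\lambda+c_3\lambda'=0$. Such a section restricts to $s^2(c_2+c_3s)$ on $C$.

Thus (∗) says that $L_t=0$ for exactly one point $t=q$, and that this point is unmarked. This does not involve $P$. ∎

**Proposition 5.2.** *Special 3-folds exist.*

*Proof.* Papadakis [Pa, Section 5.2] obtains this Hilbert series by unprojecting an embedded plane in $X_{4,6}$. We use a plane with two points identified. The 4-fold
$$T=\{x_0w-y_1y_3+y_2(y_2+x_1^2)=0\}\subset\mathbb P(1,1,2,2,2,3)$$
is quasi-smooth. Its smooth locus contains the image $\bar E$ of $\mathbb P^2$ under
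$$(x_0,x_1,y_1,y_2,y_3,w)=\big(x_0,\ x_1,\ zx_0,\ 0,\ z^2-x_1^2,\ z(z^2-x_1^2)\big).$$
This map is an immersion. It identifies only the points $(0:1:\pm1)$, and the two branches there are transversal. The ideal sheaf of $\bar E$ in $T$ is generated by
$$y_2,\quad y_1^2-x_0^2(y_3+x_1^2),\quad y_1w-x_0y_3(y_3+x_1^2),\quad w^2-y_3^2(y_3+x_1^2),$$
and the multiples of these in degree 6 generate it too.

Let $Z\subset T$ be a general sextic through $\bar E$. By Bertini, it is quasi-smooth away from $\bar E$ and has finitely many nodes on $\bar E$. One node is the double point, where the two branches are planes of the same family.

The curve $Z\cap\{x_0=x_1=0\}$ is the conic $(y_1,y_2,y_3)=(s^2,s,1)$, with six orbifold points at the zeros of a general sextic in $s$. It meets $\bar E$ transversally at $s=0$.

We compute $\operatorname{Cl}Z$. On $U=T_{\rm sm}\setminus\bar E$, the map given by the sextics through $\bar E$ is quasi-finite where $y_2\ne0$. It is generically finite on the prime divisor $\{y_2=0\}$. So it is semismall, and the Lefschetz theorem [GM, Part II, 1.2] gives $H^2(U\cap Z,\mathbb Z)=H^2(U,\mathbb Z)$. The cone over $U$ is 2-connected, so this group is generated by $\mathcal O(1)$. Hence $K_Z$ and $\bar E$ generate $\operatorname{Cl}Z$.

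Let $Y\to Z$ be the small resolution of the nodes on which the transform $E$ of $\bar E$ is relatively ample. Then $E=\mathbb P^2$ and $-K_Y|_E=\mathcal O(1)$, so $E|_E=\mathcal O(-2)$. The nef and big divisor $-K_Y+\frac12E$ contracts exactly $E$, to a point $\frac12(1,1,1)$ of a Fano 3-fold $X$ with $\operatorname{Cl}X=\mathbb ZK_X$. The only form of degree 2 vanishing on $E$ is $y_2$. So (∗) holds, with $q$ the point $s=\infty$. ∎

**Proposition 5.3.** *Every Sarkisov link from a special 3-fold ends at a special 3-fold.*

*Proof.* A link begins by extracting a maximal singularity of a mobile system $M\subset|-nK_X|$ [C1]. By [K2], this extraction is a Kawamata blow-up, or its centre lies in the smooth locus. Put $H=-K_X$, so that $H^3=3/2$.

*Smooth points.* The cycle $M^2$ would have multiplicity greater than $4n^2$ at the point [C2]. But a general member of $|2H|$ through the point meets $M^2$ properly, with intersection number $3n^2$.

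*Curves.* Let $\Gamma$ be a curve in the smooth locus, along which $M$ has multiplicity $\nu>n$. Then $H\cdot\Gamma=1$. We show that $\Gamma$ is locally planar of arithmetic genus $p$, and is cut out by forms of degree $m$ away from finitely many points, where either $m=2$ and $p\le1$, or $m=6$ and $p=0$.

If $\Gamma$ misses $C$, then $\Lambda$ maps it isomorphically to $\mathbb P^1$. Its ideal is generated in degrees 2 and 3, and we take $m=6$.

Otherwise we may assume that $x_1$ vanishes on $\Gamma$, and that $x_0$ has a single simple zero $O\in\Gamma\cap C$. Some forms of degrees 2 and 3 are nonzero at $O$. They give functions with poles of orders 2 and 3, so $\Gamma$ is $\mathbb P^1$ or a plane cubic. There are two cases.

- The image of $R_2$ on $\Gamma$ has dimension 2. Then the forms of degree 2 through $\Gamma$ cut out a smooth curve near $O$ and have no other zero on $\{x_0=0\}$. We take $m=2$.
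- This image has dimension 3. Then $p=0$, and the image of $R$ is $\mathbb C[x_0,x_0s,s^2,s^3]$. The ideal of $\Gamma$ is generated in degrees at most 6, and we take $m=6$.

Let $F$ be the exceptional divisor of the blow-up of $\Gamma$. Then $mH-F$ is nef, whereas
$$(mH-F)(nH-\nu F)^2=\tfrac32mn^2-2n\nu-(m+1-2p)\nu^2<0.$$
This is a contradiction.

*Singular points.* The 3-fold $Y$ is a weak Fano. For $B=-K_Y$ we have $B^3=B^2E=1$ and $BE^2=-2$. The divisor $G\sim2B-E$ meets $C$ only at $q$, transversally. So it contains neither $E$ nor a member of $\Lambda$, and it is prime. It satisfies $B^2G=1$ and $BG^2=-2$.

Any other prime divisor $D\sim\delta B-\varepsilon E$ has $BGD=\delta-4\varepsilon\ge0$. So $B^2D>0$, and the anticanonical morphism of $Y$ is small. Its exceptional curves are disjoint from $C$. Flop them, if there are any.

The second boundary ray of the nef cone is now a positive combination of $B$ and $G$. So the corresponding $K$-negative extremal ray is negative on $G$, and $G$ lies in the smooth locus. We apply Mori's classification [Mo]. A contraction of $G$ to a curve would give a rational curve of anticanonical degree $-1$ on a Fano 3-fold. Hence $G$ is contracted to a point. As $B^2G=1$, it is a point $P'=\frac12(1,1,1)$ of a Mori–Fano 3-fold $X'$.

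We have $\operatorname{Cl}X'=\mathbb ZK_{X'}$. The base curve of $|-K_{X'}|$ is $C$, with the marked point $P$ replaced by $q$. Condition (∗) holds at $P'$, for the divisor $E$ and the point $P$. So $X'$ is special. ∎

Every birational map between Mori fibre spaces is a composition of Sarkisov links [C1]. Theorem 2.2 follows from Propositions 5.2 and 5.3. ∎

## 6. Appendix

### 6.1. Smooth Fano 3-folds of genus 6

We prove the fact used in Section 4.3: *a general smooth Fano 3-fold of index 1 and genus 6 is not solid.*

We recall the following from [DK, Section 3 and Corollary 4.16]. A general Lagrangian $\mathcal A\subset\wedge^3\mathbb C^6$ contains no decomposable vector. For every hyperplane $V_5$, the space $\mathcal A\cap\wedge^3V_5$ has dimension at most 2.

Suppose that this dimension is 2, and write $\mathbb C^6=V_5\oplus\mathbb Ce_6$. The orthogonal of $\mathcal A\cap\wedge^3V_5$ in $\wedge^2V_5$ consists of the $\omega$ such that $\eta+e_6\wedge\omega\in\mathcal A$ for some $\eta\in\wedge^3V_5$. It carries the quadratic form $(\omega,\omega')\mapsto\eta\wedge\omega'$. This quadric meets $\operatorname{Gr}(2,V_5)$ in a smooth Fano 3-fold $X_{\mathcal A,V_5}$ of genus 6. The general one arises in this way, and its birational class depends only on $\mathcal A$.

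Write $\mathbb C^6=U\oplus M\oplus U'$, with bases $e_1,e_2$; $e_3,e_4$; $e_5,e_6$. Let $u\mapsto u'$ be the isomorphism with $e_1'=e_5$ and $e_2'=e_6$. Let $\mathcal B$ be the plane of the vectors
$$b_u=e_{12}\wedge u'+u\wedge e_{34},\qquad u\in U.$$

*Step 1: a general $\mathcal A$ contains a $\mathrm{GL}_6$-translate of $\mathcal B$.* By a tangent space computation, it suffices to find one Lagrangian $\mathcal A\supset\mathcal B$ for which the map
$$\mathfrak{gl}_6\to(\mathcal B\cdot\mathcal A)^\vee,\qquad \theta\mapsto(b\cdot a\mapsto\theta b\wedge a),$$
is onto. Here $\mathcal B\cdot\mathcal A\subset\operatorname{Sym}^2\mathcal A$.

Give $U,M,U'$ the degrees $1,0,-1$, and let $L_i$ be the graded pieces of $\wedge^3\mathbb C^6$. Thus $\mathcal B\subset L_1$ and $L_0\cong U\otimes U\otimes M$. For a general plane $\Pi\subset U\otimes U$, put
$$\mathcal A_0=(\Pi\otimes e_3)\oplus(\Pi^\perp\otimes e_4),\qquad \mathcal A=\mathcal B\oplus\mathcal A_0\oplus(\mathcal B^\perp\cap L_{-1})\oplus L_{-2}.$$
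We check surjectivity degree by degree.

- For $\theta$ in $\operatorname{Hom}(U',M)$ or $\operatorname{End}U'$, we have $\theta b_u=e_{12}\wedge\theta u'$. This gives all maps from $\mathcal B$ to $L_2$ and to $L_1/\mathcal B$.
- For $\theta\in\operatorname{Hom}(U,U')$, the form $\theta b_u\wedge b_u$ is a fixed nonzero multiple of $\theta u\wedge u'$. This gives all quadratic forms on $\mathcal B$.
- The 8-dimensional space $\operatorname{Hom}(U,M)\oplus\operatorname{Hom}(M,U')$ gives the maps $u\mapsto\sum_{i=3,4}(\xi_i\otimes u+u\otimes\zeta_i)\otimes e_i$, with $\xi_i,\zeta_i\in U$ arbitrary. For $(\xi,\zeta)\ne0$, the image of $u\mapsto\xi\otimes u+u\otimes\zeta$ is either $\wedge^2U$ or a plane in a family of dimension at most 3. Neither $\Pi$ nor $\Pi^\perp$ contains such an image. So this space maps isomorphically to $\operatorname{Hom}(\mathcal B,L_0/\mathcal A_0)$.

*Step 2: the choice of $V_5$.* By Step 1 we may assume that our general $\mathcal A$ contains $\mathcal B$. On the line of hyperplanes $V_5=U\oplus M\oplus\mathbb Cu'$ we have $b_u\in\mathcal A\cap\wedge^3V_5$.

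Suppose that this intersection always has dimension 1. Then the bundle map $\wedge^3V_5\to\mathcal A^\vee$ has kernel $\mathcal O(-1)$ and cokernel $\mathcal O(1)$. This is impossible, since $\wedge^3V_5$ has degree $-6$. So the dimension is 2 for some $u$, and by symmetry we may take $u=e_1$.

*Step 3: a pencil with a triple point.* Let $p_{ij}$ be the Plücker coordinates. The vector $b_{e_1}$ gives the equation $p_{25}=\pm p_{34}$ on $X_{\mathcal A,V_5}$. The vector $b_{e_2}=e_6\wedge e_{12}+e_{234}$ shows that the point $e_{12}$ lies on $X_{\mathcal A,V_5}$, and that the tangent hyperplane of the quadric there is $\{p_{15}=0\}$.

Put $p_{12}=1$. Then $p_{34}=p_{13}p_{24}-p_{14}p_{23}$, so $p_{15}$ and $p_{25}$ vanish to order at least 2 at this point. Hence
$$p_{j5}=p_{1j}p_{25}-p_{15}p_{2j},\qquad j=3,4,$$
vanish to order at least 3. They are linearly independent on $X_{\mathcal A,V_5}$, because $\mathcal A$ contains no decomposable vector. So they span an anticanonical pencil that is not canonical. By Lemma 3.1(2), $X_{\mathcal A,V_5}$ is not solid. ∎

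## References

[Al] V. Alexeev, General elephants of Q-Fano 3-folds, *Compositio Math.* 91 (1994).

[AO] H. Abban (Ahmadinezhad), T. Okada, Birationally rigid Pfaffian Fano 3-folds, *Algebr. Geom.* 5 (2018).

[AZ] H. Ahmadinezhad, F. Zucconi, Mori dream spaces and birational rigidity of Fano 3-folds, *Adv. Math.* 292 (2016).

[BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, Existence of minimal models for varieties of log general type, *J. Amer. Math. Soc.* 23 (2010).

[Be] A. Beauville, Fano threefolds and K3 surfaces, in *The Fano Conference*, Turin, 2004.

[BZ] G. Brown, F. Zucconi, Graded rings of rank 2 Sarkisov links, *Nagoya Math. J.* 197 (2010).

[Ca] L. Campo, Sarkisov links for index 1 Fano 3-folds in codimension 4, arXiv:2011.12209.

[C1] A. Corti, Factoring birational maps of threefolds after Sarkisov, *J. Algebraic Geom.* 4 (1995).

[C2] A. Corti, Singularities of linear systems and 3-fold birational geometry, in *Explicit birational geometry of 3-folds*, Cambridge, 2000.

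[CM] A. Corti, M. Mella, Birational geometry of terminal quartic 3-folds I, *Amer. J. Math.* 126 (2004).

[CP] I. Cheltsov, J. Park, Birationally rigid Fano threefold hypersurfaces, *Mem. Amer. Math. Soc.* 246 (2017).

[CPR] A. Corti, A. Pukhlikov, M. Reid, Fano 3-fold hypersurfaces, in *Explicit birational geometry of 3-folds*, Cambridge, 2000.

[dFH] T. de Fernex, C. Hacon, Deformations of canonical pairs and Fano varieties, *J. Reine Angew. Math.* 651 (2011).

[DK] O. Debarre, A. Kuznetsov, Gushel–Mukai varieties: classification and birationalities, *Algebr. Geom.* 5 (2018).

[DO] T. Duarte Guerreiro, T. Okada, A survey on birational rigidity of threefold weighted complete intersections, arXiv:2508.13025.

[Eb] W. Ebeling, The Poincaré series of some special quasihomogeneous surface singularities, arXiv:math/0004086.

[GM] M. Goresky, R. MacPherson, *Stratified Morse theory*, Springer, 1988.

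[IF] A. R. Iano-Fletcher, Working with weighted complete intersections, in *Explicit birational geometry of 3-folds*, Cambridge, 2000.

[IPr] V. Iskovskikh, Yu. Prokhorov, *Fano varieties*, Springer, 1999.

[IPu] V. Iskovskikh, A. Pukhlikov, Birational automorphisms of multidimensional algebraic manifolds, *J. Math. Sci.* 82 (1996).

[K1] Y. Kawamata, Boundedness of Q-Fano threefolds, *Contemp. Math.* 131 (1992).

[K2] Y. Kawamata, Divisorial contractions to 3-dimensional terminal quotient singularities, in *Higher-dimensional complex varieties*, de Gruyter, 1996.

[KMM] S. Keel, K. Matsuki, J. McKernan, Log abundance theorem for threefolds, *Duke Math. J.* 75 (1994).

[Ko] J. Kollár, Kodaira's canonical bundle formula and adjunction, in *Flips for 3-folds and 4-folds*, Oxford, 2007.

[Mo] S. Mori, Threefolds whose canonical bundles are not numerically effective, *Ann. of Math.* 116 (1982).

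[O1] T. Okada, Birational Mori fiber structures of Q-Fano 3-fold weighted complete intersections, *Proc. Lond. Math. Soc.* 109 (2014).

[O2] T. Okada, Birationally superrigid Fano 3-folds of codimension 4, arXiv:1901.06689.

[O3] T. Okada, Birationally solid Fano 3-fold hypersurfaces, arXiv:2305.06183.

[Pa] S. Papadakis, Some calculations on type II₁ unprojection, arXiv:0708.0727.

[Pu] A. Pukhlikov, *Birationally rigid varieties*, Amer. Math. Soc., 2013.

[Sa] T. Sano, On deformations of Q-Fano 3-folds, *J. Algebraic Geom.* 25 (2016), arXiv:1203.6323.

[SD] B. Saint-Donat, Projective models of K3 surfaces, *Amer. J. Math.* 96 (1974).

[To] B. Totaro, Jumping of the nef cone for Fano varieties, *J. Algebraic Geom.* 21 (2012).

[Wa] P. Wagreich, Algebras of automorphic forms with few generators, *Trans. Amer. Math. Soc.* 262 (1980).
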